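# THE SCALING LIMIT OF PLANAR MAPS CARRYING AN OFF-CRITICAL POTTS MODEL

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a random planar map with $n$ edges, weighted by the partition function of the Fortuin–Kasteleyn model with parameter $q\in(0,4)$ and by an arbitrary weight per vertex. We prove that, for every value of the edge parameter except one explicit value, the map and its dual, rescaled by $n^{-1/4}$, converge in the Gromov–Hausdorff sense to the Brownian sphere. This covers the ferromagnetic Ising and three-state Potts models on planar maps at every non-critical temperature, and the symmetric Fortuin–Kasteleyn maps away from their self-dual point.

## 1. Introduction

The aim of this paper is to determine the large-scale geometry of a random planar map that interacts with a spin system. Le Gall [LG1] proved that uniform $2p$-angulations with $n$ faces, rescaled by $n^{-1/4}$, have subsequential Gromov–Hausdorff limits, and he identified their topology and dimension. The limit was later shown to be unique [LG2, Mi2]. It is now called the Brownian sphere, and we denote it by $\mathbf S$.

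Theoretical physics predicts that the domain of attraction of $\mathbf S$ extends far beyond maps with weights on their faces. If a map is weighted by the partition function of a lattice model, the model should leave the limit unchanged unless it is tuned to its critical point [BK]. We prove this for the Potts and Fortuin–Kasteleyn (FK) models with $q<4$.

We first define the model. An *FK map* is a pair $(M,\omega)$, where $M$ is a planar map rooted at a half-edge and $\omega$ is a set of edges of $M$, called open. Let $\omega^*$ be the set of edges of the dual map $M^*$ that cross the other edges of $M$. The connected components of $\omega$ and $\omega^*$, isolated vertices included, are the primal and dual *clusters*. Their numbers are $k(\omega)$ and $k(\omega^*)$. Given $a,b,w>0$, let $\mathbb P_n$ be the law on FK maps with $n$ edges defined by
$$\mathbb P_n(M,\omega)\ \propto\ w^{|\omega|}\,a^{k(\omega)}\,b^{k(\omega^*)} .$$
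Put $q=ab$. By Euler's formula, the marginal weight of a map $M$ with $v$ vertices is proportional to $b^{-v}\sum_\omega (bw)^{|\omega|}q^{k(\omega)}$. This is the general FK partition function with a weight per vertex.

We assume throughout that $q<4$, and write $\sqrt q=2\cos\pi\theta$ with $0<\theta<1/2$. The function
$$H(\varphi)=\theta\cos(\theta\varphi)\sin\varphi-\sin(\theta\varphi)\cos\varphi$$
vanishes at $0$ and has derivative $(1-\theta^2)\sin(\theta\varphi)\sin\varphi>0$ on $(0,\pi)$. We may therefore define $\varphi_c\in(0,\pi)$ and $w_c=w_c(a,b)$ by
$$\sqrt b\,H(\varphi_c)=\sqrt a\,H(\pi-\varphi_c),\qquad w_c=\sqrt{\frac ab}\;\frac{\sin(\theta\varphi_c)}{\sin(\theta(\pi-\varphi_c))}.\tag{1}$$

Our main result (Theorem 3.1) says that **if $w\ne w_c$, then $M$ and $M^*$, with their graph distances multiplied by suitable constants times $n^{-1/4}$, converge in distribution to the Brownian sphere.**

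Two cases deserve mention.

* If $a=b$, we obtain the maps studied by Sheffield [Sh], and $w_c=1$ is the self-dual point.
* If $a=q$, $b=1$ and $w=\nu-1$, we obtain the $q$-state Potts model with weight $\nu>1$ per monochromatic edge. For $q=2$, (1) gives $\tan(\varphi_c/4)=1/\sqrt5$ and $\nu_c=(3+\sqrt5)/2$. This is the Ising transition found by Bernardi and Bousquet-Mélou [BBM].

The proof has three parts. No tree encoding of the distances in these maps is known, so we use the decomposition into clusters. We first show that, when $w\neq w_c$, the clusters of one kind are regular critical Boltzmann maps and those of the other kind are subcritical. Next we show that a large FK map has a single giant cluster, whose faces have almost independent contents. These contents create shortcuts at every scale. The key step is to prove that the shortcuts only multiply distances by a constant. For this we explore the giant cluster with exponential clocks and read the exploration backwards. The reversed exploration is homogeneous in space and time, so subadditivity applies to it.

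We now turn to earlier work. Convergence to $\mathbf S$ is known for regular critical Boltzmann maps [LG2, AA]. It is also known for several classes related to uniform maps by substitution; see [AFL, St1, St2]. For the Ising model on triangulations, local limits and clusters were studied in [AMS, AM, CT]. At the self-dual point, the preprints [OA] obtain Liouville quantum gravity for $q<4$ and the continuum random tree for $q>4$. We know of no earlier metric scaling limit covering the off-critical phases.

Several of our tools have predecessors. The use of subadditivity to compare distances is due to Curien and Le Gall [CL] for triangulations, and was extended by Lehéricy [Le]. We use the peeling process of Budd [Bu1]. Its time reversal appears in work of Kammerer [Ka] on maps with large degrees. The cluster decomposition and the functional equations of Section 5 come from Borot, Bouttier and Guitter [BBG], who also analysed the critical points; see also [GJSZ]. The factor $\sqrt q/2$ in Lemma 5.3 has a counterpart in [Bu2]. Berestycki and Da Silva [BDS] have studied the sharpness of the transition when $a=b$, and we claim no priority for that part of Proposition 3.3. Smoothing by pendant components, as in Section 6, is a familiar device in the study of giant cores [St1].

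The paper is organized as follows. Section 2 collects preliminaries and states three lemmas on Boltzmann maps. Section 3 states the main results and deduces the scaling limit from three intermediate statements. Section 4 contains the key step. Section 5 determines the phase of the clusters. Section 6 proves the technical estimates, including the existence of the giant cluster.

We do not treat $q\geq4$ or $w=w_c$, and the scaling constants that we obtain are not explicit.

## 2. Preliminaries

The letter $C$ denotes a positive constant that may change from line to line, and $\mathrm{poly}(k)$ denotes a bound of the form $C(1+k)^C$. We write $O(s^{-\infty})$ for a quantity smaller than every power of $1/s$. The abbreviation "whp" means "with probability tending to one".

### 2.1 Boltzmann maps

Let $\mathbf g=(g_k)_{k\ge1}$ be positive weights. A *disk* of perimeter $p$ is a rooted planar map whose root face has degree $p$; the boundary need not be simple. Its weight is the product of $g_{\deg f}$ over the other faces. Let $W_p$ be the total weight of these disks, with $W_0=1$. Let $W_p^\bullet$ be the total weight of those with a marked vertex. We assume that all $W_p$ are finite, and write $P_p$ and $P_p^\bullet$ for the normalized laws.

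We recall the slice form [BG] of the bijection of [BDG]. Give weight $u\le1$ to every unmarked vertex. Then $W^\bullet_p(u)=[z^0](z^{-1}+S+Rz)^p$, where $(R,S)$ is the least nonnegative solution of
$$R=u+\sum_k g_k[z^1](z^{-1}+S+Rz)^{k-1},\qquad S=\sum_k g_k[z^0](z^{-1}+S+Rz)^{k-1}.\tag{2}$$
The solution is finite for $u<1$. It stays finite at $u=1$, because $R\geq 3g_4R^2$ and $S\ge g_3S^2$.

Under $P_p^\bullet$, (2) describes a Galton–Watson forest with two types. Label the vertices by their distance to the marked vertex. Each node of the forest is attached to an edge. The leaves coming from the term $u$ correspond to the unmarked vertices, and the other nodes correspond to faces. The labels around such a face form a path with steps in $\{-1,0,1\}$. Its up steps and level steps are the children of types $R$ and $S$. The roots of the forest come in the same way from the boundary.

Set $c_\pm(u)=S\pm2\sqrt R$ and $c=c_+(1)$. Since $W_p=\int_0^1W_p^\bullet(u)\,du$, we have
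$$W_p=\int s^p\rho(ds),\qquad \rho=\int_0^1\mathrm{Arcsine}[c_-(u),c_+(u)]\,du.\tag{3}$$
The support of the probability measure $\rho$ is an interval contained in $(-c,c]$, with right end $c$. Its density is positive on a dense open subset of this interval. In particular $W_p\le c^p$ and $W_p=c^{p+o(p)}$. We also use Tutte's equation and the cylinder formula [Ey, Chapter 3]:
$$W_p=\sum_kg_kW_{p+k-2}+\sum_{i+j=p-2}W_iW_j,\qquad j\,\frac{\partial W_p}{\partial g_j}=\sum_{h\ge1}h\,\chi_h(p)\chi_h(j),\tag{4}$$
where $\chi_h(p)=[z^h](S+\sqrt R(z+z^{-1}))^p$ at $u=1$.

The weights are *regular* if $\sum g_kr^k<\infty$ for some $r>c$. They are *critical* or *subcritical* according as the mean matrix of the forest has spectral radius equal to $1$ or less than $1$ [Mi1].

Suppose that the weights are regular and subcritical. The implicit function theorem applied to (2) shows that the $W_p$ remain finite, and that $c$ changes little, when $g_k$ is increased by $\varepsilon r^{-k}$ with $r>c$ fixed and $\varepsilon$ small. The same holds if the edges are given a weight slightly larger than $1$. Hence
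$$P_p(\text{more than }s\text{ edges})\le C^{p+1}e^{-s/C}.\tag{5}$$
Moreover $W_p\asymp c^pp^{-3/2}$, by (3).

Suppose that the weights are regular and critical. Then [Bu1] we have $W_p\sim Cc^pp^{-5/2}$ and $W_p^\bullet\sim Cc^pp^{-1/2}$, and
$$\nu(k-2)=g_kc^{k-2}\quad(k\geq1),\qquad \nu(-l-2)=2W_lc^{-l-2}\quad(l\geq0)\tag{6}$$
defines a centered probability measure on $\mathbb Z$. Let $z_m$ be the total weight of rooted maps with $m$ vertices, all faces being weighted, and let $\mathbb Q_m$ be the corresponding law. We rely on the following result.

**Theorem A** ([AA]). *For regular critical weights, the map with law $\mathbb Q_m$, equipped with its graph distance $d$ multiplied by a constant times $m^{-1/4}$ and with the uniform probability on vertices, converges to $\mathbf S$ in the Gromov–Hausdorff–Prokhorov sense.*

The space $\mathbf S$ is homeomorphic to the sphere [LGP], and its measure has full support. The next three lemmas concern regular critical weights. They are proved in Section 6.

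**Lemma 2.1.** *For $p\geq1$ and $v\geq2$ we have $P_p^\bullet(v\text{ vertices})\le Cv^{-3/2}\min(p,v/p)$. For fixed $p$ this probability is equivalent to $C_pv^{-3/2}$. Moreover $z_m\sim Cm^{-5/2}$.*

**Lemma 2.2.** *There are exponentially decaying constants $\beta_k>0$ with the following property. Uniformly in $p\le\sqrt s$, outside an event of $P_p$-probability $O(s^{-\infty})$, a disk with $v\le s$ vertices satisfies:*

*(i) its inner faces have degree at most $\log^2s$;*

*(ii) for every $k$, the number of faces of degree $k$ is within $s^{0.55}$ of $\beta_kv$;*

*(iii) its diameter is at most $p+s^{0.26}$.*

**Lemma 2.3.** *Fix $j$ boundary corners. Under $P_p$, the number of edges incident to the vertices of these corners is stochastically dominated by a sum of $j$ independent geometric variables, whose parameter does not depend on $p$.*

### 2.2 Clusters and rings

Let $(M,\omega)$ be an FK map. Through every corner of $M$, draw an edge from its vertex to the dual vertex of its face. Add the edges of $\omega$ and $\omega^*$. This gives a triangulation $\mathcal T$ in which every triangle has exactly one side in $\omega\cup\omega^*$.

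The triangles form *rings*. A ring runs between a face of a primal cluster, of some degree $j$, and a face of a dual cluster, of some degree $l$. It consists of $j+l$ triangles in an arbitrary cyclic order. The clusters, joined by the rings, form a tree.

An *FK disk of type $k$* is what lies on one side of a ring. It consists of an outer cluster, which is a disk of perimeter $k$, and of a *filling* for each inner face of that cluster. A filling is a ring together with an FK disk of the opposite kind.

Give weight $x=tw$ to open edges, $y=t$ to closed edges, and $a$ or $b$ to every cluster other than the outer one. Let $F_k$ and $F_k^*$ be the total weights of FK disks of type $k$ with primal and dual outer cluster, respectively. As in [BBG],
$$F_k=x^{k/2}W_k(\mathbf g),\qquad g_j=x^{j/2}\,b\sum_{l\ge0}\binom{j+l-1}{l}F_l^*.\tag{7}$$
The symmetric equations hold for $F^*$ and $\mathbf g^*$, with $y$ and $a$ in place of $x$ and $b$. The pair $(F,F^*)$ is the least solution of this system. Put $\gamma=\sqrt x\,c(\mathbf g)$ and $\gamma^*=\sqrt y\,c(\mathbf g^*)$.

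Let $t_c$ be the supremum of those $t$ for which all $F_k$ and $F_k^*$ are finite. It is positive, because the number of FK disks grows at most exponentially with the number of edges. For $t<t_c$, the convergence of $\sum_jg_jW_{j-1}$ in (4) forces
$$\gamma+\gamma^*\le1.\tag{8}$$
Since $\gamma\geq2\sqrt x$, it follows that $t_c<\infty$. It also follows that $F_k,F_k^*\le1$, so finiteness and (8) persist at $t_c$.

**From now on $t=t_c$.** By (7), both weight sequences are regular if the inequality (8) is strict.

After normalization, an FK disk is a multitype Galton–Watson tree of clusters. The outer cluster is a Boltzmann disk and, given this cluster, its faces are filled independently. Similarly, consider the FK maps rooted at an open half-edge whose root cluster has $m$ vertices. They have total weight $az_m$. Under the normalized law, the root cluster has law $\mathbb Q_m$ and all its faces are filled independently. We denote this extended law by $\mathbb Q_m$ as well.

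### 2.3 Local metrics

A face of degree $k$ has $k$ sides and $2k$ *ports*, a port being a side together with one of its two ends. Each port lies on a half-edge of the map.

Suppose that each face $f$ of a Boltzmann map carries a symmetric cost function $\Delta_f$ on pairs of its ports, with values in $\{0,1,2,\dots\}$. Given the map, these functions are independent, and the law of $\Delta_f$ depends only on $\deg f$ and is invariant under rotations of $f$. A *path* is a sequence of moves, each between two ports of one face, such that each move starts on the half-edge where the previous one ended. Let $D(e,e')$ be the least cost of a path between the half-edges $e$ and $e'$.

Write $\|\Delta_f\|=\max\Delta_f$. We call $D$ a *local metric* if the following conditions hold.

**(L1)** For some $\varepsilon>0$, $\ \sum_kg_kc^k\,E[e^{\varepsilon(k+\|\Delta_f\|)}\mid \deg f=k]<\infty$.

**(L2)** Either every move of zero cost joins two ports at the same vertex, or every move of zero cost joins two ports of the same side.

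We write $d(e,e')$ for the graph distance between the origins of $e$ and $e'$. It is a local metric: take for $\Delta_f$ the distance along the boundary polygon of $f$.

## 3. Main results

**Theorem 3.1.** *Let $a,b,w>0$, with $ab<4$ and $w\ne w_c(a,b)$. There are constants $c_1,c_2>0$ such that, under $\mathbb P_n$,*
$$\Big((M,\ c_1n^{-1/4}d_M),\ (M^*,\ c_2n^{-1/4}d_{M^*})\Big)\ \xrightarrow[n\to\infty]{(d)}\ (\mathbf S,\mathbf S)$$
*for the Gromov–Hausdorff topology. The two limits are the same Brownian sphere.*

It follows from the next three statements, which are proved in Sections 4, 5 and 6 respectively.

**Theorem 3.2.** *Let $\mathbf g$ be positive, regular and critical, and let $D$ be a local metric. There is a constant $\kappa>0$ such that $m^{-1/4}\max_{e,e'}|D(e,e')-\kappa\,d(e,e')|$ tends to $0$ in $\mathbb Q_m$-probability.*

**Proposition 3.3.** *If $w\neq w_c$, then $\gamma+\gamma^*<1$, and exactly one of $\mathbf g$ and $\mathbf g^*$ is critical.*

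**Proposition 3.4.** *Suppose that $w\neq w_c$ and that $\mathbf g$ is critical. There are $\alpha>0$ and laws $\widetilde{\mathbb P}_n$ on FK maps with $n$ edges, rooted at an open half-edge, with the following properties. Here $m$ is the number of vertices of the root cluster.*

*(i) After forgetting the root, the total variation distance between $\widetilde{\mathbb P}_n$ and $\mathbb P_n$ tends to $0$.*

*(ii) The law of the root cluster is within $o(1)$, in total variation, of a mixture of laws $\mathbb Q_m$ with $m=\alpha n+o(n)$.*

*(iii) If the events $\mathcal E_m$ do not depend on the fillings of faces of degree one, and if $\mathbb Q_m(\mathcal E_m)\to0$, then $\widetilde{\mathbb P}_n(\mathcal E_m)\to0$.*

*(iv) Whp, every vertex of $M$ is within $d_M$-distance $n^{1/5}$ of the root cluster. Also every vertex of $M^*$ is within $d_{M^*}$-distance $n^{1/5}$ of a face of $M$ incident to an edge of that cluster.*

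**Proof of Theorem 3.1.** Duality exchanges $(a,b,w)$ with $(b,a,1/w)$, and $w_c(b,a)=1/w_c(a,b)$. By Proposition 3.3 we may thus assume that $\mathbf g$ is regular critical. By Proposition 3.4(i) we may work under $\widetilde{\mathbb P}_n$.

We define two local metrics on the root cluster. For the first, view a face $f$ as a polygon with distinct corners, together with the part of $M$ that it contains. Let $\Delta_f$ be the graph distance between corners in this map. The resulting metric is $d_M$.

For the second, consider the subgraph of $M^*$ contained in $f$. Two ports of the same side are at cost $0$. For two different sides, the cost is one plus the distance in this subgraph between the faces of $M$ incident to them. The resulting metric is the distance in $M^*$ between midpoints of dual edges.

In both cases (L2) holds, and $\|\Delta_f\|$ is at most the length of the ring in $f$. So (L1) follows from (7) and $\gamma+\gamma^*<1$. Neither metric depends on the fillings of faces of degree one.

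By Theorem 3.2 and Proposition 3.4(iii), each of the two metrics differs from a positive multiple of $d$ by $o(n^{1/4})$, uniformly and in probability. By (iv), the rescaled spaces $M$ and $M^*$ are therefore at Gromov–Hausdorff distance $o(1)$ from rescaled copies of the root cluster. By (ii) and Theorem A, the rescaled root cluster converges to $\mathbf S$. $\square$

## 4. The key step

This section proves Theorem 3.2. We work under $\mathbb Q_m$ and put $\ell_m=\log^2m$.

### 4.1 An exploration

Choose a uniform vertex $v_*$, and give each side of each face an independent exponential clock with mean one. At time $0$ only the root face is explored. The clocks of a face start when the face is explored.

When the clock of a side on the boundary of the explored region rings, that side is peeled as in [Bu1]. Either a new face is revealed, or the side is glued to another boundary side. In the second case the unexplored region splits into two disks, and the one not containing $v_*$ is explored at once.

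The exploration stops at the time $T$ when the unexplored disk is reduced to $v_*$. Let $\tau(e)$ be the time at which the edge $e$ is peeled or swallowed. The last edge to be peeled, $e_*$, is incident to $v_*$. The *lineage* of a boundary side consists of its face, then the face from which that face was revealed, and so on back to the root face.

**Lemma 4.1.** *Whp, all clocks are at most $\ell_m$, and for all $e,e'$,*
$$D(e,e')+|\tau(e)-\tau(e')|\le C(d(e,e')+\ell_m),\qquad d(e,e')\le C(D(e,e')+\ell_m).\tag{9}$$
*Moreover, whp, the faces of any lineage that are explored during any time interval of length $s$ satisfy $\sum(\deg f+\|\Delta_f\|)\le C(s+\ell_m)$.*

**Proof.** A *chain* is a sequence of distinct faces $f_1,\dots,f_k$ in which consecutive faces are linked, either always by an edge, or always by two corners at a common vertex. In the second case the linking vertices must be distinct.

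Erasing the linking edges, or splitting the linking vertices, merges the faces of a chain. This produces a disk of perimeter at most $\sum\deg f_i$. The map and the chain can be recovered from this disk, the degrees, and the relative position of the two links in each face. Since $W_p\le c^p$, the total weight of pairs (unrooted map, chain), with an additional factor $\prod_i\phi(f_i)$, is at most
$$\Big(C\sum_jj\,g_jc^j\,E[\phi(f)\mid\deg f=j]\Big)^k.$$
Rooting the map and conditioning on its size cost a factor $\mathrm{poly}(m)$, by Lemmas 2.1 and 2.2.

Let $\sigma_f$ be the sum of $\deg f$, $\|\Delta_f\|$ and the clocks of $f$. Take $\phi=e^{\varepsilon\sigma_f}$ and use (L1). Then take $\phi=e^{-A\xi}$, where $\xi$ is the clock of the outgoing link and $A$ is large. Markov's inequality gives the following, whp.

(a) Every chain of length $k$ has $\sum\sigma_{f_i}\le C(k+\log m)$.

(b) If such a chain is linked by edges, the clocks of its outgoing links add up to at least $k/C-C\log m$.

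Cutting along a self-avoiding path of $k$ edges produces a disk of perimeter $2k$. With Lemma 2.3, the same argument gives, whp:

(c) Every such path touches at most $C(k+\log m)$ faces.

The faces touching a geodesic from $e$ to $e'$ contain a chain from $e$ to $e'$ linked by edges. Along this chain, both the cost and the increase of $\tau$ are at most $\sum\sigma_{f_i}$. So (a) and (c) give the first bound in (9).

By (L2), a path of cost $k$ yields a chain of at most $k$ faces that joins its ends, up to one edge at each end. So (a) gives the second bound. The statement on lineages follows from (b) and (a). The bound on clocks is immediate. $\square$

### 4.2 The reversed exploration

A *front* is a cyclic or bi-infinite sequence of sides separated by corners. We let it evolve in a parameter called *depth*, by the following events.

* For $k\ge2$, each block of $k-1$ consecutive sides is covered at rate $\nu(k-2)$ by a face of degree $k$. The remaining side of this face replaces the block.
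* Each corner is split at rate $\nu(-1)$ by one new side, which bounds a face of degree one.
* Each corner is split at rate $\nu(-l-2)$ by $l+2$ new sides. The first and last of these are glued together, and the other $l$ are filled by an independent disk with law $P_l$.

All faces receive independent costs. The part built up to depth $s$ is a *layer*. Its *top* and *bottom* are the fronts at depths $0$ and $s$. The lineage of a side consists of the successive faces that cover it and its replacements.

On a cyclic front of length $p$, a face with $k-1>p$ kills the process; this occurs at rate $p\nu(k-2)$. Let $\Pi_p$ be the resulting sub-probability law of the layer of depth $s$, with a marked top side.

An *arc* is a set of consecutive corners, together with the adjacent sides. The descendants of its corners form an arc at every depth. The part of the layer built on it, including the lineages of its two extreme sides, is a *strip*. On the bi-infinite front, strips form consistent Markov processes with finite rates, and this defines the dynamics.

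On a cyclic front, a strip undergoes the same events as on the line as long as the complementary arc has descendants. We shall use this in the following form:

**(S)** *On the event that the complementary arc survives, the law of a strip is dominated by the law of the same strip on the line.*

For $s<r<T$, let $\Lambda_r$ be the layer explored during $(r-s,r]$, with a uniformly marked top side. Let $O_r$ be the unexplored disk at time $r$, and let $|O_r|$ be its number of vertices.

**Lemma 4.2.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for every depth $s$ and every set $B$ of layers,*
$$\int_s^\infty\mathbb Q_m\big(r<T,\ |O_r|\ge\varepsilon m,\ \Lambda_r\in B\big)\,dr\le C_\varepsilon\sum_{p\geq1}p^{-3/2}\min(p,m/p)\,\Pi_p(B).$$

**Proof.** Give each rooted pointed map its Boltzmann weight, without conditioning on its size. Consider the histories up to time $r$ in which the boundary has lengths $p_0,\dots,p_j=p$ for durations $t_0,\dots,t_j$. Sum over the positions of the events and over the swallowed disks, and integrate over $r$. By (6), the resulting measure is
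$$\frac{c^{-p}W_p^\bullet}{p}\cdot g_{p_0}c^{p_0}\prod_{i<j}\nu(p_{i+1}-p_i)\prod_{i\le j}p_ie^{-p_it_i}\,dt_i .$$
Given the history, $O_r$ has law $P_p^\bullet$. The positions of the events are uniform as seen from the marked side.

Read backwards, the two products describe the reversed dynamics. The part of the history before time $r-s$ contributes the factor $\sum_kg_kc^kG(k,p')$. Here $p'$ is the length of the bottom, and $G$ is the Green function of the walk with step law $\nu$, killed on leaving $\{1,2,\dots\}$.

Decompose this walk at its minimum. Since the renewal mass functions of the ladder heights are bounded, we get $G(k,p')\le Ck$. The factor above is therefore bounded.

It remains to require that the map has $m$ vertices, which prescribes $|O_r|\in[\varepsilon m,m]$, and to divide by $mz_m$. Lemma 2.1 and the bound $c^{-p}W^\bullet_p\le Cp^{-1/2}$ give the result. $\square$

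Put
$$\psi(u)=\sum_j\nu(j)(e^{uj}-1),\qquad \psi_0(u)=\sum_{j<0}\nu(j)(e^{uj}-1)+(e^u-1)\sum_{j>0}j\nu(j).$$
The law $\nu$ is centered, its positive part has exponential tails, and $\nu(-l)\sim Cl^{-5/2}$. Hence $\psi$ and $\psi_0$ are both equivalent, as $u\downarrow0$, to the same multiple of $u^{3/2}$.

**Lemma 4.3.** *Consider an arc with $x$ corners, and let $X_t$ be its number of descendants at depth $t$.*

*(i) Let $u_t$ solve $\dot u=-\psi(u)$, with $u_0>0$ small. On the line or on a cycle, $P(\inf_{t\le s}X_t\le y)\le\exp(u_0y-u_sx)$.*

*(ii) On the line, the probability that two or more of the $x$ corners have descendants at depth $s$ is at most $C(x/s^2)^2+o(1)\,x/s^2$, as $s\to\infty$.*

**Proof.** For $j<0$, each corner is replaced by $1+|j|$ corners at rate $\nu(j)$. For $j>0$, each block of $j$ corners is deleted at rate $\nu(j)$. The overlaps $o$ of these blocks with the arc satisfy $o\le j$ and add up to $jx$. By convexity,
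$$jx(e^u-1)\le\sum(e^{uo}-1)\le x(e^{uj}-1).$$
The generator $\mathcal L$ of $X$ on the line thus satisfies
$$x\psi_0(u)\le e^{ux}\mathcal Le^{-ux}\le x\psi(u).$$
The upper bound also holds on a cycle. So $\exp(-u_{s-t}X_t)$ is a supermartingale, and (i) follows by optional stopping.

The lower bound shows in the same way that a single corner survives to depth $s$ with probability at most $u^0_s$, where $\dot u^0=-\psi_0(u^0)$ and $u_0^0=\infty$. For fixed $u_0$, both $u_s$ and $u^0_s$ are equivalent to the same multiple of $s^{-2}$.

Let $N$ be the number of surviving corners. Then, by (i) with $y=0$,
$$P(N\geq2)\le E[N]-P(N\geq1)\le xu^0_s-1+e^{-xu_s}\le x(u_s^0-u_s)+(xu_s)^2.\qquad\square$$

### 4.3 The time constant

On the line, fix a top side. For each of its two ports, consider the least cost of a path in the layer from that port to the bottom at depth $s$. Let $\mathsf t(s)$ and $\mathsf t^-(s)$ be the larger and the smaller of these two costs.

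**Lemma 4.4.** *There is $\mu\in[0,\infty)$ such that $\mathsf t(s)/s$ and $\mathsf t^-(s)/s$ converge to $\mu$ in $L^1$.*

**Proof.** Following the lineage bounds $\mathsf t(s)$ by a compound Poisson process with finite variance. The end of an optimal path to depth $s$ is determined by the layer of depth $s$. The dynamics seen from that end is an independent copy of the original one. Hence $\mathsf t(js)$ is bounded by a sum of $j$ independent copies of $\mathsf t(s)$, and $E\,\mathsf t$ is subadditive.

Put $\mu=\inf_sE\,\mathsf t(s)/s$. The law of large numbers gives $E(\mathsf t(s)/s-\mu)^+\to0$. Since $E\,\mathsf t(s)\ge\mu s$, convergence in $L^1$ follows. Finally, $\mathsf t-\mathsf t^-$ is at most $\|\Delta_f\|$, where $f$ is the first face of the lineage. $\square$

Fix $\varepsilon>0$. Choose $s_0$ and then $L$ such that the analogue of $\mathsf t(s_0)$, restricted to the strip with $L$ corners on each side of the starting side, has mean less than $(\mu+\varepsilon)s_0$.

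Let $s$ be $\eta m^{1/4}$, rounded to a multiple of $s_0$, where $\eta>0$ will be small. On the top of a cyclic layer of depth $s$, choose $K$ evenly spaced sides, starting from the marked one, and call them *marks*. Let $\varepsilon'=\varepsilon/(4C)$, where $C$ is the constant of Lemma 4.1. The layer is *good* if the following conditions hold.

**(G1)** Between any two consecutive marks, at most one corner has descendants at depth $\varepsilon's$.

**(G2)** From each port of each mark, some path in the layer reaches the bottom at cost at most $(\mu+\varepsilon)s$.

**(G3)** If the lineages of three marks $e_1,e_2,e_3$ do not merge, then every path in the layer from $e_1$ to the bottom that avoids the lineages of $e_2$ and $e_3$ has cost at least $(\mu-\varepsilon)s$.

**Lemma 4.5.** *For $\delta>0$,*
$$\limsup_{K\to\infty}\ \limsup_{m\to\infty}\ \sup_{\delta\sqrt m\le p\le\sqrt m/\delta}\Pi_p(\text{not good})\le4e^{-\delta/(C\eta^2)}.$$

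**Proof.** Divide the top into four equal arcs, and apply Lemma 4.3(i) with $u_0=s^{-2}$ and $y=m^{1/4}$. Except with probability $4e^{-\delta/(C\eta^2)}+o(1)$, each of the four arcs keeps more than $m^{1/4}$ corners up to depth $s$. We work on this event.

By (S) and Lemma 4.3(ii), (G1) fails with probability at most
$$CK\Big(\frac{p}{K\varepsilon'^2s^2}\Big)^2+o(1).$$
For fixed $\delta,\eta,\varepsilon$, this is $O(1/K)+o(1)$.

For (G2), descend in $s/s_0$ stages. Each stage uses the strip of width $2L$ around the side reached at the previous stage. At each stage, the complementary arc dies with probability at most $\exp(-m^{1/4}/C)$, by Lemma 4.3(i). So (S) and the law of large numbers show that (G2) fails with probability $o(1)$.

In (G3), the path stays in the strip between $e_2$ and $e_3$ that contains $e_1$, and the complementary arc survives. By (S) and Lemma 4.4, (G3) fails with probability at most $K^3P(\mathsf t^-(s)<(\mu-\varepsilon)s)=o(1)$. $\square$

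### 4.4 Proof of Theorem 3.2

Let $e_0$ be the root half-edge. We first show that
$$m^{-1/4}\big(D(e_0,e_*)-\mu T\big)\longrightarrow0\quad\text{in probability}.\tag{10}$$
We work on the event of Lemma 4.1. By (9) and Theorem A, $m^{-1/4}T$ is tight.

Call a time $r$ *central* if $\varepsilon m^{1/4}\le r\le T-\varepsilon m^{1/4}$. At such a time, the boundary of the explored region is connected and separates $e_0$ from $v_*$. By (9), it is at distance at least $\varepsilon m^{1/4}/C$ from both. The Brownian sphere has no cut point, and its measure has full support. So Theorem A provides $\varepsilon_1>0$ such that, with probability at least $1-\varepsilon$ for large $m$, at all central times,
$$|O_r|\ge\varepsilon_1m\quad\text{and the boundary has $d$-diameter at least }\varepsilon_1m^{1/4}.\tag{11}$$

Cut the exploration at the times $(j+U)s$, $j\geq 0$, where $U$ is independent and uniform on $[0,1]$. A layer is central if its top is at a central time.

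The sum of $p^{-3/2}\min(p,m/p)$ over all $p$ is $O(m^{1/4})$. Its part outside $[\delta\sqrt m,\sqrt m/\delta]$ is $O(\sqrt\delta\,m^{1/4})$. Choose $\delta$ small, then $\eta$ small, then $K$ large. By Lemmas 4.2 and 4.5, with probability at least $1-2\varepsilon$ for large $m$, (11) holds and the central layers that are not good have total depth at most $\varepsilon m^{1/4}$. We also take $\eta$ much smaller than $\varepsilon$ and $\varepsilon_1$.

In a good layer, (G1) implies that the lineage of any top side merges with that of a mark before depth $\varepsilon's$. By Lemma 4.1, every top port is therefore joined to a mark by a path in the layer of cost at most $\varepsilon s$.

*Upper bound.* Start from $e_*$. Cross each good central layer by going to a mark and then using (G2). Follow lineages everywhere else. This gives
$$D(e_0,e_*)\le(\mu+2\varepsilon)T+C\varepsilon m^{1/4}.$$

*Lower bound.* Consider an optimal path from $e_*$ to $e_0$, and a good central layer $\Lambda_r$. After its last visit to an edge with $\tau>r$, the path crosses $\Lambda_r$ from top to bottom. Crossings of different layers use different moves.

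Suppose that this crossing costs less than $(\mu-2\varepsilon)s$. Then there is a path in the layer from a mark $e_1$ to the bottom, with cost less than $(\mu-\varepsilon)s$. By Lemma 4.1, this path stays within $d$-distance $Cs$ of $e_1$. Likewise, every lineage in the layer stays within $d$-distance $Cs$ of its top side.

The top is connected and satisfies (11), and each of its sides is within distance $Cs$ of a mark. So there are marks $e_2,e_3$ such that $e_1,e_2,e_3$ are at mutual distances at least $\varepsilon_1m^{1/4}/10$. Since $\eta$ is small, their lineages do not merge, and our path avoids those of $e_2$ and $e_3$. This contradicts (G3). Hence
$$D(e_0,e_*)\ge(\mu-2\varepsilon)T-C\varepsilon m^{1/4},$$
and (10) follows.

Now apply (10) also to the local metric $d$, whose time constant we call $\mu_0$. By (9) and Theorem A, neither $d(e_0,e_*)$ nor $D(e_0,e_*)$ is $o(m^{1/4})$ in probability. So $\mu_0>0$ and $\mu>0$. With $\kappa=\mu/\mu_0$, we obtain $D(e_0,e_*)-\kappa\,d(e_0,e_*)=o(m^{1/4})$ in probability.

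Given the unrooted map, $e_0$ is a uniform half-edge and $v_*$ is a uniform vertex. Whp there are at most $Cm$ half-edges. By Theorem A, for each $\varepsilon>0$, the smallest proportion of vertices in a ball of radius $\varepsilon m^{1/4}$ is bounded away from $0$ in probability. The same is then true for half-edges. Thus, whp, every pair of half-edges is within distance $\varepsilon m^{1/4}$ of a pair for which $|D-\kappa d|\le\varepsilon m^{1/4}$. The first bound in (9) completes the proof. $\square$

## 5. The phase of the clusters

In this section we prove Proposition 3.3. Let $\varrho$ and $\varrho^*$ be the measures (3), dilated by $\sqrt x$ and $\sqrt y$. Their moments are $F_k$ and $F^*_k$. Let $I$ be the support of $\varrho$, and let $J$ be the image of the support of $\varrho^*$ under $s\mapsto1-s$. By (8), $I$ lies to the left of $J$. The two intervals touch exactly when $\gamma+\gamma^*=1$. Define
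$$Z_1(\lambda)=\sqrt a\int\frac{\varrho(ds)}{\lambda-s},\qquad Z_2(\lambda)=\sqrt b\int\frac{\varrho^*(ds)}{\lambda-(1-s)},$$
$$f_1=2Z_1-\sqrt q\,Z_2-X\lambda,\qquad f_2=2Z_2-\sqrt q\,Z_1-Y(\lambda-1),$$
where $X=\sqrt a/x$ and $Y=\sqrt b/y$.

**Lemma 5.1.** *The function $Z_1$ is bounded near $\gamma$, and $Z_2$ is bounded near $1-\gamma^*$. Except possibly at a common point of $I$ and $J$, the functions $f_1$ and $f_2$ extend continuously to both sides of $I$ and $J$. The boundary values of $f_1$ on $I$, and those of $f_2$ on $J$, are purely imaginary.*

**Proof.** By (2), $R'(u)\geq1$ and $S'(u)\geq0$, so $c_+'(u)$ is bounded below. Therefore $\int_0^1|\lambda-c_+(u)|^{-1/2}du$ is bounded. With (3), this gives the first claim.

Let $\mathsf W=Z_1/\sqrt a$ and $v(\lambda)=\lambda/x+\sqrt b\,Z_2(\lambda)$. By (7),
$$v(\lambda)=\lambda/x-\sum_jx^{-j/2}g_j\lambda^{j-1}\quad\text{for }|\lambda|<1-\gamma^*.$$
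Tutte's equation says that $\int v(s)\varrho(ds)/(\lambda-s)=\mathsf W(\lambda)^2$ for large $\lambda$, and hence for all $\lambda\notin I$. Therefore
$$\frac{f_1^2}{a}=(2\mathsf W-v)^2=v^2-4\int\frac{v(\lambda)-v(s)}{\lambda-s}\,\varrho(ds).$$
The right side is holomorphic for $|\lambda|<1-\gamma^*$. So $f_1$ has continuous boundary values on $I\setminus J$, and these agree up to sign. They are complex conjugates, and they differ on the dense set where $\varrho$ has positive density. They are thus purely imaginary.

The argument for $f_2$ on $J$ is symmetric. Continuity of $Z_1$ and $Z_2$, and hence of both $f_1$ and $f_2$, follows. $\square$

**Lemma 5.2.** *If $\gamma+\gamma^*=1$, then $w=w_c$.*

**Proof.** In this case $I\cup J$ is an interval. On its complement consider
$$\xi=f_1+e^{i\pi\theta}f_2=2i\sin(\pi\theta)\,(Z_2-e^{i\pi\theta}Z_1)-X\lambda-e^{i\pi\theta}Y(\lambda-1).\tag{12}$$
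By Lemma 5.1, $\xi$ is bounded near $I\cup J$. On $J$ we have $\operatorname{Im}\xi=(2\cos\pi\theta-\sqrt q)\operatorname{Im}Z_2=0$. In the same way, $e^{-i\pi\theta}\xi$ is real on $I$.

There are unique $k>0$ and $\varphi\in(0,\pi)$ such that
$$\lambda=\gamma+\frac{k}{\zeta+\zeta^{-1}-2\cos\varphi}$$
maps the upper half-plane conformally onto the complement of $I\cup J$ in the Riemann sphere. The positive axis goes to $J$, the negative axis goes to $I$, and $e^{i\varphi}$ goes to $\infty$. A real $\zeta$ with $|\zeta|<1$ corresponds to the upper side of the slit, and $1/\zeta$ corresponds to the same point on the lower side.

The function $\zeta^{-\theta}\xi$ is real on $\mathbb R\setminus\{0\}$ and has a simple pole at $e^{i\varphi}$. It is $O(|\zeta|^{-\theta})$ at $0$ and at $\infty$. By reflection,
$$\xi=\zeta^\theta\,\frac{A_0+A_1\zeta}{\zeta^2-2\zeta\cos\varphi+1},\qquad A_0,A_1\in\mathbb R .$$

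The measures $\varrho$ and $\varrho^*$ are positive. By (12), the jump $\xi(\lambda+i0)-\xi(\lambda-i0)$ is therefore nonnegative on $J$ and lies in $-e^{i\pi\theta}\mathbb R_+$ on $I$. As $\zeta\to0$, this jump equals $A_0\zeta^\theta+O(|\zeta|^{1-\theta})$. Since $\theta<1/2$, the first condition gives $A_0\geq0$ and the second gives $A_0\le0$. Hence
$$\xi=A(\lambda-\gamma)\zeta^\theta\quad\text{for some real }A.$$

Put $\sigma=k/(2\sin\varphi)$ and $z=\lambda-\gamma$. Expanding at $z=\infty$ gives
$$\xi=Ae^{i\theta\varphi}\Big(z-i\theta\sigma-\frac{\theta\sigma^2(\theta+i\cot\varphi)}{2z}+O(z^{-2})\Big).$$
We compare this with (12). The coefficient of $z$ gives $\arg(X+e^{i\pi\theta}Y)=\theta\varphi$, that is,
$$w\sqrt{b/a}=\frac YX=\frac{\sin(\theta\varphi)}{\sin(\theta(\pi-\varphi))}.$$
The coefficient of $1/z$ shows that $ie^{-i\theta\varphi}(\sqrt b-e^{i\pi\theta}\sqrt a)$ is a real multiple of $\theta+i\cot\varphi$. With $\varphi'=\pi-\varphi$, this reads
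$$\theta\big(\sqrt b\cos\theta\varphi-\sqrt a\cos\theta\varphi'\big)=\cot\varphi\,\big(\sqrt b\sin\theta\varphi+\sqrt a\sin\theta\varphi'\big).$$
Equivalently, $\sqrt b\,H(\varphi)=\sqrt a\,H(\varphi')$. So $\varphi=\varphi_c$ and $w=w_c$. $\square$

Assume from now on that $w\neq w_c$. Then $\gamma+\gamma^*<1$. Fix $r>\gamma$ and $r^*>\gamma^*$ with $r+r^*<1$.

Write (7) and its symmetric counterpart as $\mathbf F=\Phi_t(\mathbf F)$, where $\mathbf F=(F,F^*)$. The map $\Phi_t$ is given by power series with nonnegative coefficients. Let $\mathcal K$ be its differential at $\mathbf F$, and let $\mathbf r=((r^k)_{k\geq0},((r^*)^k)_{k\geq0})$.

**Lemma 5.3.** *For $j\geq1$, we have $\mathcal K^j\mathbf r\le C(\sqrt q/2)^j\,\big((\gamma^k)_k,((\gamma^*)^k)_k\big)$.*

**Proof.** Let $\eta$ be a signed measure on $[-r^*,r^*]$, and perturb $F_l^*$ by $\int s^l\eta(ds)$. By (7), the series $\sum_jx^{-j/2}g_j\lambda^j/j$ changes by $-b\int\log(1-\lambda/(1-s))\,\eta(ds)$.

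Let $I_1=\sqrt x\,[c_-(1),c_+(1)]$, and parametrize it by $\lambda=\sqrt x\,(S+2\sqrt R\cos\vartheta)$. For $z>\gamma$, write $z=\sqrt x\,(S+\sqrt R(\zeta+1/\zeta))$ with $\zeta>1$. For $h\geq1$, the $h$-th Fourier coefficient of $-\log(z-\lambda)$ in the variable $\vartheta$ is $\zeta^{-h}/h$. Also $1+2\sum_{h\ge1}\zeta^{-h}\cos h\vartheta$ is the Poisson kernel. So (4) shows that $F_k$ changes by
$$\frac b2\int\eta(ds)\int\lambda^k\,(\mathrm{Hm}_{1-s}-\mathrm{Hm}_\infty)(d\lambda),$$
where $\mathrm{Hm}_z$ is the harmonic measure on $I_1$ seen from $z$.

This is the moment sequence of a measure on $I_1$ with total mass zero. If $\eta$ itself has total mass zero, the term $\mathrm{Hm}_\infty$ disappears, and the total variation is multiplied by at most $b/2$. In the opposite direction the factor is $a/2$. Start from Dirac masses at $r$ and $r^*$, and iterate. $\square$

**Proof of Proposition 3.3.** Suppose first that both sequences are subcritical. Choose $\kappa_1\in(\sqrt q/2,1)$ and put $\mathbf v=\sum_{j\ge0}\kappa_1^{-j}\mathcal K^j\mathbf r$. Then $\mathbf r\le\mathbf v\le C\mathbf r$ and $\mathcal K\mathbf v\le\kappa_1\mathbf v$.

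By the stability of regular subcritical weights (Section 2.1), there is $\varepsilon_0>0$ such that $\Phi_{(1+\varepsilon_0)t_c}(\mathbf F+\varepsilon_0\mathbf v)\le C\mathbf r$. Since all coefficients are nonnegative, for small $\varepsilon$ we get
$$\Phi_{(1+\varepsilon^2)t_c}(\mathbf F+\varepsilon\mathbf v)\le\mathbf F+\varepsilon\mathcal K\mathbf v+C\varepsilon^2\mathbf r\le\mathbf F+\varepsilon\mathbf v.$$
The least fixed point is then finite for some $t>t_c$. This contradicts the definition of $t_c$.

Suppose next that both sequences are critical. The fact that (6) is a centered probability measure means that $f_1(\gamma)=f_1'(\gamma)=0$. Likewise $f_2'(\lambda_2)=0$, where $\lambda_2=1-\gamma^*$. On $[\gamma,\lambda_2]$, the function $A=-Z_1'$ is positive and decreasing, and $B=-Z_2'$ is positive and increasing. The two conditions read
$$\sqrt q\,B(\gamma)=X+2A(\gamma),\qquad \sqrt q\,A(\lambda_2)=Y+2B(\lambda_2).$$
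Multiplying them gives $q\,A(\lambda_2)B(\gamma)>4A(\gamma)B(\lambda_2)\geq4A(\lambda_2)B(\gamma)$. This contradicts $q<4$. $\square$

## 6. Proof of the technical estimates

### 6.1 The lemmas of Section 2

**Proof of Lemma 2.1.** Nodes of type $S$ alone form a subcritical process. So the second equation in (2) defines $S$ as a power series in $R$, with nonnegative coefficients, that converges beyond $R(1)$. The first equation then takes the form $R=u\Psi(R)$. The series $\Psi$ is aperiodic, has nonnegative coefficients, and converges beyond $R(1)$. Criticality means that $R\Psi'(R)=\Psi(R)$ at $R(1)$.

Let $N$ be the number of nodes of type $R$ with no ancestor of that type. Lagrange inversion gives
$$P_p^\bullet(v+1\text{ vertices})=E\Big[\frac Nv\,P(\Sigma_v=-N\mid N)\Big],$$
where $\Sigma$ is an independent centered aperiodic random walk with exponential moments.

We have $E[N]\le Cp$. Also $P(N<p/C)\le Ce^{-p/C}$, since $N$ is at least the number of up steps of the boundary path. The local limit theorem gives $P(\Sigma_v=-j)\le Cv^{-1/2}\min(1,v/j^2)$. The upper bound follows, and so does the equivalent for fixed $p$.

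Finally, $mz_m=\sum_pg_pW_p^\bullet P_p^\bullet(m\text{ vertices})$. Dominated convergence gives the equivalent for $z_m$. $\square$

**Proof of Lemma 2.2.** We may work under $P_p^\bullet$, at the cost of a factor $\mathrm{poly}(p)$. Reveal the nodes one at a time. The nodes of each type then form an i.i.d. sequence with exponential moments.

By Bernstein's inequality, the following holds outside probability $O(s^{-\infty})$. For every $j\le Cs$, the numbers of leaves, of faces of each degree, and of children of each type among the first $j$ nodes of a given type are within $s^{0.51}$ of their means. Moreover none of these faces has degree above $\log^2s$.

The number of vertices then determines the number of nodes of type $R$, up to $O(s^{0.51})$. This in turn determines the number of nodes of type $S$, with the same accuracy, since these alone are subcritical. We obtain (i) and (ii), and the forest has at most $Cs$ nodes.

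If the height exceeds $s^{0.51}$, then at least $s^{0.51}/2$ generations have at most $Cs^{0.49}$ nodes. By Kolmogorov's estimate for critical branching processes, each such generation is followed with probability at least $1/2$ by extinction within $C's^{0.49}$ generations. So the height is at most $s^{0.51}$, outside probability $O(s^{-\infty})$.

Give each node the mean of the two labels of its edge. Reversing the order of the steps in the path of a node preserves the law of the forest. It changes the sign of the increments from this node to its children. Along an ancestral line, the increments therefore have independent symmetric signs, and they are bounded by $\log^2s$. Hoeffding's inequality bounds all their partial sums by $s^{0.255}\log^4s$. Since labels are distances to the marked vertex, (iii) follows. $\square$

**Proof of Lemma 2.3.** Peel the disk without filling in any hole. Call a corner of a hole *active* if its vertex contains one of the chosen corners. At each step, peel a side adjacent to an active corner.

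The number of active corners never increases. In a hole of perimeter $p'\geq2$, it decreases if the two sides of the corner are glued together. This has probability $W_{p'-2}/W_{p'}\geq1/C$. If $p'=1$, it decreases if a face of degree one is revealed, which has probability $g_1/W_1$.

When no active corner remains, all the edges to be counted have been peeled. Each step peels one edge, and the lemma follows. $\square$

### 6.2 The tree of clusters

We now work under the assumptions of Proposition 3.4. Let $\mathsf M$ be the mean matrix of the tree of clusters. Its entries are $\mathcal K_{kl}\mathbf F_l/\mathbf F_k$. By Lemma 5.3 and the asymptotics of $W_k$, every polynomially bounded function $\phi$ of the type satisfies
$$\mathsf M^j\phi(k)\le(\sqrt q/2)^j\,\mathrm{poly}(k).\tag{13}$$
Also, by (7), the type of the FK disk that fills a face of degree $k$ has all its moments bounded by $\mathrm{poly}(k)$.

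Below, the *weight* of a set of FK maps refers to the weights of Section 2.2. A rooted FK map consists of two FK disks, glued along a ring next to the root. Since $\gamma+\gamma^*<1$, the total weight of maps for which this ring has length $l$ decays exponentially in $l$.

**Lemma 6.1.** *(i) A filling of a face of degree $k$ has more than $s$ edges with probability at most $\mathrm{poly}(k)s^{-3/2}$.*

*(ii) For small $\delta>0$, the FK maps with $n$ edges in which no primal cluster has at least $\delta n$ vertices have total weight $O(n^{-10})$.*

**Proof.** Let $V$ be a nonnegative, polynomially bounded function of the type. For a cluster of type $k$, let $U$ be its number of edges plus the sum of $V$ over its children.

For a primal cluster, Lemma 2.1 gives $P_k(\text{more than }s\text{ vertices})\le C(1+k)^3s^{-3/2}$. Suppose that $k\le\sqrt s$ and that the cluster has at most $s/C$ vertices. Then Lemma 2.2 and moment inequalities for independent variables show that $U\le s$, outside probability $O(s^{-\infty})$. For a dual cluster, (5) shows that $U\le s$ outside probability $O(s^{-\infty})$, provided that $k$ is at most a small power of $s$. In all cases,
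$$P(U>s)\le\mathrm{poly}(k)\,s^{-3/2}.\tag{14}$$

Taking $V=0$, we see that the mean number $\phi(k)$ of edges of a cluster is polynomially bounded. Now take $V=\sum_{j\geq0}\mathsf M^j\phi$, which is polynomially bounded by (13). Then $E[U]=V(k)$.

Explore the clusters of an FK disk one at a time. Let $k_0,k_1,\dots$ be their types, and let $U_0,U_1,\dots$ be the corresponding variables. The total number of edges is
$$N=V(k_0)+\sum_i\big(U_i-V(k_i)\big).$$
Fix $L>0$. On the event that all $U_i$ are at most $L$, the quantity $N-V(k_0)$ is bounded by the final value of the martingale with increments
$$U_i\mathbf 1_{\{U_i\le L\}}-E\big[U_i\mathbf 1_{\{U_i\le L\}}\mid\text{past}\big].$$
By (14), these increments have conditional variance at most $\mathrm{poly}(k_i)\sqrt L$. By (13), $E\sum_i\mathrm{poly}(k_i)\le\mathrm{poly}(k_0)$. Take $L=s$. A union bound and Chebyshev's inequality give (i).

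For (ii), re-rooting costs a factor at most $2n$. So we may discard the maps that have a ring longer than $\log^2n$. There are at most $n+2$ clusters, and one of the two FK disks has at least $n/2$ edges.

Take $L=\delta_1n$. If all $U_i$ are at most $L$, the martingale reaches $n/3$ while its predictable variance is at most $n^{1.6}$. By Freedman's inequality [Fr], this has probability at most $(Cn^{-0.4}/\delta_1)^{1/(3\delta_1)}$. This is $O(n^{-10})$ when $\delta_1$ is small.

Otherwise, some $U_i$ exceeds $\delta_1n$. By the estimates leading to (14), outside probability $O(n^{-\infty})$ the corresponding cluster is primal and has at least $\delta_1n/C$ vertices. $\square$

### 6.3 Proof of Proposition 3.4

Let $\mu_k$ be $k/2$ plus the mean number of edges of a filling of degree $k$. Define $\alpha$ by $1/\alpha=\sum_k\beta_k\mu_k$. Fix $\delta<\alpha/2$ as in Lemma 6.1.

Let $\widetilde{\mathbb P}_n$ be $\mathbb P_n$ conditioned on the root lying in a primal cluster with at least $\delta n$ vertices. If $N$ is the total number of edges, then
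$$\widetilde{\mathbb P}_n\ \propto\sum_{\delta n\le m\le n+1}z_m\,\mathbb Q_m(\,\cdot\,;N=n).\tag{15}$$
Call the root cluster *typical* if all its faces have degree at most $\log^2m$ and it satisfies Lemma 2.2(ii) with $s=m$. This fails with $\mathbb Q_m$-probability $O(m^{-\infty})$.

*Step 1: smoothing.* Let $\sigma$ be the number of edges in a filling of degree one. It takes each of the values $0$ and $1$ with positive probability. Moreover $P(\sigma>s)\asymp s^{-3/2}$. The upper bound is Lemma 6.1(i). The lower bound follows from Lemma 2.1, because the filling contains a primal cluster of type $1$ with positive probability. Consequently
$$|E\,e^{i\vartheta\sigma}|\le1-|\vartheta|^{3/2}/C\qquad(|\vartheta|\le\pi).$$
In a typical cluster, select two disjoint *blocks* of $\lfloor\beta_1\delta n/3\rfloor$ faces of degree one. By Fourier inversion, the law $\pi$ of the total size of the fillings in one block satisfies
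$$\pi(j)\le Cn^{-2/3},\qquad|\pi(j+1)-\pi(j)|\le Cn^{-4/3}.\tag{16}$$

*Step 2: values of $m$ far from $\alpha n$.* Given a typical cluster, $N$ is a constant plus a sum of independent variables, and its mean is $m/\alpha+O(n^{0.6})$. By Lemma 6.1(i) and truncation, any partial sum of these variables deviates from its mean by $s\geq n^{2/3}$ with probability at most $Cns^{-3/2}$.

Split the sum into the two blocks and the rest. Suppose that $N=n$ and that $s=|n-m/\alpha|\geq n^{2/3}$. Then one of the three parts deviates from its mean by at least $s/4$. Apply (16) to a block different from that part. This gives
$$\mathbb Q_m(N=n)\le Cn^{1/3}s^{-3/2}+O(n^{-\infty}).$$
The terms of (15) with $|m-\alpha n|>An^{2/3}$ thus have total mass at most $CA^{-1/2}n^{-5/2}$.

*Step 3: values of $m$ close to $\alpha n$.* Let $N^\circ$ be defined like $N$, but with exactly $\lfloor\beta_k\alpha n\rfloor$ faces of degree $k$ for each $k$, and rounded down to an integer. Consider a typical cluster with $|m-\alpha n|\le An^{2/3}$.

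We can couple $N$ and $N^\circ$ so that they share one block and differ by only $O(n^{2/3})$ fillings. By the law of large numbers, $N-N^\circ=(m-\alpha n)/\alpha+o(n^{2/3})$ in $L^1$. The second bound in (16) then gives, uniformly over these clusters,
$$\mathbb Q_m(N=n\mid\text{root cluster})=P\big(N^\circ=\lfloor n-(m-\alpha n)/\alpha\rfloor\big)+o(n^{-2/3}).\tag{17}$$
The variables $n^{-2/3}(N^\circ-n)$ are tight, and the law of $N^\circ$ also satisfies (16). So, for large $A$, the sum of the right side of (17) over these values of $m$ is bounded below by a positive constant.

Hence (15) has total mass at least $n^{-5/2}/C$. The main term of (17) depends on the cluster only through $m$. Together with Step 2, this proves (ii).

*Step 4: contiguity.* Let the events $\mathcal E_m$ be independent of the fillings in one block. By (16),
$$\mathbb Q_m(\mathcal E_m;N=n)\le Cn^{-2/3}\,\mathbb Q_m(\mathcal E_m)+O(n^{-\infty}).$$
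Sum this over $|m-\alpha n|\le An^{2/3}$, use Steps 2 and 3, and let $A\to\infty$. We find that $\widetilde{\mathbb P}_n(\mathcal E_m)\to0$ whenever $\mathbb Q_m(\mathcal E_m)\to0$. This proves (iii).

By Lemma 6.1(i), whp under $\mathbb Q_m$ no filling has $n^{0.7}$ edges or more. Apply the preceding statement to the fillings outside the first block, and then to those outside the second. It follows that the same is true whp under $\widetilde{\mathbb P}_n$.

*Step 5: forgetting the root.* Let $\varpi$ be the proportion of edges that lie in primal clusters with at least $\delta n$ vertices. On unrooted FK maps, $\widetilde{\mathbb P}_n$ is $\mathbb P_n$ biased by $\varpi$. By Lemma 6.1(ii) and Step 3, we have $\delta/2\le\varpi\le1$ whp under $\mathbb P_n$. Under $\widetilde{\mathbb P}_n$, the root cluster is whp the only such cluster, and $\varpi$ converges in probability to the constant $\frac\alpha2\sum_kk\beta_k$. This proves (i).

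*Step 6: the depth of the fillings.* Each of the following sets of FK maps with $n$ edges has weight $O(n^{-\infty})$. For the first four, we re-root at the offending ring, cluster or vertex.

* Some ring is longer than $\log^2n$.
* Some dual cluster has more than $\log^4n$ edges. Here we use (5).
* Some vertex has degree above $\log^2n$ in its primal cluster. Here we use Lemma 2.3.
* Some primal cluster with at most $n^{0.7}$ vertices has diameter above $n^{0.19}$. Here we use Lemma 2.2(iii).
* The tree of clusters has depth above $\log^2n$. Here we use (13).

By Step 3, none of these events occurs, whp under $\widetilde{\mathbb P}_n$. By Step 4, every cluster other than the root cluster has at most $n^{0.7}$ vertices. Therefore every vertex of the triangulation $\mathcal T$ is within distance $Cn^{0.19}\log^2n$ of the root cluster in $\mathcal T$.

The first three bounds also show that all vertex and face degrees of $M$ are bounded by a power of $\log n$. Distances in $M$ and in $M^*$ thus exceed those in $\mathcal T$ by at most such a factor. This proves (iv), and completes the proof of Proposition 3.4 and of Theorem 3.1. $\square$
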